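\documentclass[a4paper,10pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[hmargin=2.5cm,vmargin=3.5cm]{geometry}
\numberwithin{equation}{section}

\theoremstyle{definition}
\newtheorem{Def}{Definition}[section]
\theoremstyle{plain}
\newtheorem{Prop}[Def]{Proposition}
\newtheorem{Cor}[Def]{Corollary}
\newtheorem{Thm}[Def]{Theorem}
\newtheorem{Lem}[Def]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\ff}{\mathfrak{f}}
\newcommand{\sss}{\mathfrak{s}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\WW}{\mathcal{W}}
\newcommand{\QQ}{\mathcal{Q}}

\title[]{Real-analytic rigidity of quasi-affine actions of groups with property (T)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider real-analytic actions of a group with Kazhdan's property (T) that are smoothly conjugate to a quasi-affine action. Under a semisimplicity condition, which is automatic in higher rank, we prove that the conjugacy can be chosen real-analytic. As a consequence, the local rigidity theorem of Fisher and Margulis for higher rank groups and lattices holds in the real-analytic category, and a real-analytic action of a Kazhdan group that preserves a smooth Riemannian metric also preserves a real-analytic one.
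\end{abstract}

\maketitle

\section*{Introduction}

A basic question about a group action on a compact manifold is whether it admits any essential perturbation. The action is called locally rigid when all nearby actions are conjugate to it. This notion depends on the category. In the real-analytic one we perturb among analytic actions and ask for an analytic conjugacy. The smooth theory does not decide this problem, since a smooth conjugacy between analytic actions need not be analytic, even up to a symmetry (Section~\ref{sec:remarks}).

The natural setting for rigidity, proposed by Zimmer, is that of a semisimple Lie group whose simple factors have real rank at least two, or of a lattice in it. The standard volume preserving actions of these groups are the affine actions on compact homogeneous spaces, the isometric actions, and the skew products of the two. They are called quasi-affine. After many results on the hyperbolic case (see e.g.~\cite{ks97,mq01} and the survey~\cite{fisher07}), Fisher and Margulis~\cite{fm05,fm09} proved that all of them are locally rigid in the smooth category.

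Much less is known in the analytic category. De la Llave~\cite{llave97} showed how to prove that conjugacies of Anosov systems are analytic, by working along the stable and unstable leaves. Zeghib treated some analytic actions of lattices on tori (see~\cite{fisher07}). The closest result we know is due to Stolovitch and Zhao~\cite{sz23}. By a KAM scheme they obtain analytic local rigidity of \emph{isometric} actions that satisfy a Diophantine condition, for perturbations that are small in a complex neighborhood of the manifold. A general quasi-affine action has both hyperbolic and neutral directions, and to our knowledge its analytic local rigidity has remained open.

Here we settle this problem. Our main result, Theorem~\ref{thm:main}, is global: an analytic action of a Kazhdan group that is smoothly conjugate to a quasi-affine action of class~$\QQ$ (Definition~\ref{def:Q}) is analytically conjugate to it. In higher rank every analytic quasi-affine action belongs to that class. Hence the theorem of Fisher and Margulis holds in the analytic category (Corollary~\ref{cor:local}), and the perturbation need only be small in the $C^\infty$ topology. In the isometric case no smallness is needed at all (Corollary~\ref{cor:metric}).

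The method comes from linear PDE theory. Ara\'ujo, Ferra and Ragognette~\cite{afr21} proved that global hypoellipticity implies global analytic hypoellipticity for a class of operators invariant under a compact group. They apply one fixed a priori estimate to all powers of an operator that commutes with the equation, so that solutions become analytic vectors, and they treat the other directions microlocally. Earlier forms of this idea are in~\cite{ch94,christ94,bccj16}. We use it on the nonlinear conjugacy equation. The commuting operators are the derivatives in the neutral directions (Section~\ref{sec:class}). Property~(T) and hyperbolicity together give an a priori estimate that loses no derivatives (Section~\ref{sec:estimates}), and this allows us to iterate it in the presence of a nonlinearity (Section~\ref{sec:vectors}).

Finally, in Section~\ref{sec:main} we deal with the fact that the centralizer of the action may be infinite dimensional. Most smooth conjugacies are then not analytic, and we must first select the right one.

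\section{Preliminaries}

All manifolds are compact and without boundary, and analytic means real-analytic. An analytic manifold embeds analytically in a Euclidean space~\cite{grauert58}. It therefore has analytic metrics, and smooth maps between analytic manifolds can be $C^\infty$-approximated by analytic ones.

Throughout, $\Gamma$ is a second countable Lie group, possibly discrete, with property~(T). An action is analytic if the map $\Gamma\times M\to M$ is analytic. We use two facts from~\cite{bhv08}. First, every continuous affine isometric action of $\Gamma$ on a real Hilbert space has a fixed point. Second, there are a compact symmetric set $S\subset\Gamma$ and $c_0>0$ such that, for every continuous orthogonal representation $U$,
\begin{equation}\label{eq:T}
 \sup_{\gamma\in S}\|U_\gamma f-f\|\ge c_0\|f-\Pi f\|,
\end{equation}
where $\Pi$ is the orthogonal projection onto the invariant vectors. We are free to enlarge $S$.

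We write $\|\cdot\|_s$ for the $H^s$ norm on a manifold $N$. For maps into a Euclidean space we add the squares of the norms of the components, so the constants in the next two inequalities do not depend on the target. If $s>\dim N/2$, then
\begin{equation}\label{eq:algebra}
 \|f\otimes g\|_s\le C\|f\|_s\|g\|_s .
\end{equation}
If $P_1,\dots,P_l$ are scalar operators of order $s$ with continuous coefficients, whose principal symbols have no common nonzero real zero, then for smooth $f$
\begin{equation}\label{eq:elliptic}
 \|f\|_s\le C\Big(\|f\|_0+\sum_i\|P_if\|_0\Big).
\end{equation}
When the coefficients are smooth, every $f\in L^2$ with all $P_if\in L^2$ lies in $H^s$ and satisfies~\eqref{eq:elliptic}. We also recall that, for $s>\dim N/2$, a function $\Theta(x,v)$ of class $C^s$ and $\|w\|_s\le R$, one has $\|\Theta(\cdot,w)\|_s\le C_R\|\Theta\|_{C^s}$.

Let $N\subset\R^q$ carry an analytic volume $m$, and let $\phi_t$ be a continuous flow on $N$. A continuous function $f$ is \emph{analytic along} $\phi$ if the map $t\mapsto f\circ\phi_t\in C(N,\C)$ extends holomorphically to a disc about $0$. We call $\phi$ \emph{admissible} if it preserves $m$ and the coordinate functions are analytic along it. Its velocity is then a continuous vector field.

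\begin{Lem}\label{lem:contract}
Let $\sigma$ be a representation of $\Gamma$ on a Euclidean space $V$ that is a direct sum of irreducible representations with unbounded image. Then there are finitely many $\gamma_j\in\Gamma$ and subspaces $V_j$ spanning $V$ such that $\sigma(\gamma_j)V_j=V_j$ and $|\sigma(\gamma_j)X|\le|X|/2$ for $X\in V_j$.
\end{Lem}
\begin{proof}
We may assume that $V$ is irreducible. Then the algebra spanned by $\sigma(\Gamma)$ is simple, so its trace form is nondegenerate. If all eigenvalues of all $\sigma(\gamma)$ had modulus one, the traces of $\sigma(\gamma)\sigma(\gamma')$ would be bounded, and hence so would $\sigma(\Gamma)$. Thus some $\sigma(\gamma)$ has a nonzero stable subspace. The span of all stable subspaces is invariant, so it equals $V$. Choose finitely many of them that span $V$, and replace the corresponding elements by large powers.
\end{proof}

\section{A class of actions}\label{sec:class}

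Let $H$ be a connected Lie group, $\Lambda$ a cocompact lattice in it, and $B=H/\Lambda$. We regard $X\in\hh$ as the vector field on $B$ with flow $b\mapsto\exp(tX)b$. A diffeomorphism of $B$ is \emph{affine} if it has the form $x\Lambda\mapsto h\alpha(x)\Lambda$, where $h\in H$ and $\alpha$ is an automorphism of $H$ with $\alpha(\Lambda)=\Lambda$. An affine action of $\Gamma$ preserves the invariant volume of $B$ and defines a representation $\pi(\gamma)X=\gamma_*X$ on $\hh$.

Let $Y$ be an analytic Riemannian manifold of dimension $n$, with isometry group $K$. Given an affine action on $B$ and a cocycle $\iota:\Gamma\times B\to K$, the formula
\[
 \rho_0(\gamma)(b,y)=(\gamma b,\iota(\gamma,b)y)
\]
defines an action on $M=B\times Y$, which following~\cite{fm09} is called \emph{quasi-affine}.

\begin{Def}\label{def:Q}
The action $\rho_0$ belongs to \emph{class $\QQ$} if
\begin{enumerate}
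\item the affine action and the cocycle are analytic, and
\item the representation $\pi$ is completely reducible.
\end{enumerate}
\end{Def}

From now on we fix such an action. Write $\hh=\hh_0\oplus\hh_1$, where $\hh_0$ is the sum of the bounded irreducible summands and $\hh_1$ is the sum of the others. We choose an inner product for which $\pi$ is orthogonal on $\hh_0$. Lemma~\ref{lem:contract} provides elements $\gamma_j$ and contracted subspaces $\sss_j$ that span $\hh_1$. It also applies to the dual of $\hh_1$. We put all these elements and their inverses in $S$.

It is convenient to work on a parallelizable space. Let $F$ be the orthonormal frame bundle of $Y$. Let $\ff=\R^n\oplus\mathfrak{so}(n)$ be its canonical parallelism, made of the standard horizontal and the fundamental vector fields. These fields are analytic, commute with $K$ and preserve the canonical volume. Put $N=B\times F$, with the product volume $m$ and the projection $p:N\to M$. The action lifts to $N$, where we write it as $x\mapsto\gamma x$. It preserves $m$ and each field in $\ff$, and it commutes with $O(n)$. We denote by $\hat X=(X,0)$ the product lift of $X\in\hh$. For a finite dimensional representation $(\sigma,\EE)$ and $f:N\to\EE$ we set
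\[
 U_\gamma f=\sigma(\gamma)\,f\circ\gamma^{-1}.
\]

Unless $\iota$ is constant on $B$, the lifts $\hat X$ are not permuted by $\Gamma$. The next two lemmas correct them.

\begin{Lem}\label{lem:stable}
For $X\in\sss_j$ there is an admissible flow
\[
 \phi^X_t(b,y)=(\exp(tX)b,\ \omega_X(t,b)y),\qquad \omega_X(t,b)\in K,
\]
such that
\begin{equation}\label{eq:equiv}
 \phi^{cX}_t=\phi^X_{ct},\qquad \gamma_j\circ\phi^X_t=\phi^{\pi(\gamma_j)X}_t\circ\gamma_j .
\end{equation}
For $|X|\le1$, the maps $\omega_X$ and $\phi^X$ extend holomorphically in $t$ to a fixed disc, with uniform bounds. If $\sigma$ is orthogonal and $f\in L^2(N,\EE)$, then
\begin{equation}\label{eq:mautner}
 \lim_{l\to\infty}\|(U_{\gamma_j}^{-l}f)\circ\phi^X_t-U_{\gamma_j}^{-l}f\|_0=0 .
\end{equation}
\end{Lem}
\begin{proof}
Realize $K$ as a group of orthogonal matrices. Write $\gamma=\gamma_j$ and $\iota_l=\iota(\gamma^l,\cdot)$, and put $\omega_l=\iota_l(\exp(tX)b)^{-1}\iota_l(b)$. The cocycle identity gives
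\[
 \omega_{l+1}=\omega_l\cdot\iota_l(b)^{-1}q_l\,\iota_l(b),\qquad
 q_l=\iota_1\big(\exp(t\pi(\gamma)^lX)\gamma^lb\big)^{-1}\iota_1(\gamma^lb).
\]
We have $q_l=I+O(2^{-l}|tX|)$ for real $t$, and also for complex $t$ in a fixed disc when $|X|\le1$. Since $\iota_l(b)$ is orthogonal, $\omega_l$ converges uniformly to a limit $\omega_X=I+O(|tX|)$. The flow property and~\eqref{eq:equiv} follow by passing to the limit. The flow preserves $m$ because it covers a volume preserving flow and acts on the fibers through $K$.

By~\eqref{eq:equiv}, the norm in~\eqref{eq:mautner} equals $\|f\circ\phi_t^{\pi(\gamma)^lX}-f\|_0$. These maps preserve $m$ and tend uniformly to the identity, so the norm tends to zero.
\end{proof}

A vector field on $N$ that is tangent to $F$ is the same thing as a map $N\to\ff$. Thus a map $a:N\to\hh_0^*\otimes\ff$ defines lifts $\hat X+a(X)$ of the fields $X\in\hh_0$. Define $T_\gamma a$ by
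\[
 \gamma_*\big(\hat X+a(X)\big)=\widehat{\pi(\gamma)X}+(T_\gamma a)(\pi(\gamma)X).
\]
Then $T_\gamma a=U_\gamma a+T_\gamma0$, where $U$ is orthogonal on $L^2$ and $(T_\gamma0)(x)$ is analytic in $(\gamma,x)$. Let $\mathcal K\subset L^2(N,\hh_0^*\otimes\ff)$ be the closed subspace of those $a$ for which, on almost every fiber, each $a(X)$ is generated by an element of the Lie algebra of $K$. It is invariant under $U$ and $T$.

\begin{Lem}\label{lem:lift}
There is a smooth $a\in\mathcal K$ with $\Pi a=0$ and $T_\gamma a=a$ for all $\gamma\in\Gamma$.
\end{Lem}
\begin{proof}
Property (T) gives a fixed point $a\in\mathcal K$, and after subtracting $\Pi a$ we have $\Pi a=0$. On each fiber, $a$ lies in one fixed finite dimensional $K$-invariant space of smooth maps on $F$. By~\eqref{eq:elliptic} it therefore suffices to show that $\hat X^ka\in L^2$ for all $k$, whenever $X\in\hh_0$ or $X\in\sss_j$.

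For $X\in\hh_0$ we interpolate, in the manner of~\cite{fm05}. Put $a_0=0$ and $a_{l+1}=\frac12(a_l+T_\gamma a_l)$, where $\gamma\in S$ is chosen by~\eqref{eq:T} so that $U_\gamma$ moves $a_l-a$ by at least $\frac12c_0\|a_l-a\|_0$. This is possible since $\Pi(a_l-a)=0$ at each step. The parallelogram law gives $\|a_l-a\|_0\le\theta^l\|a\|_0$ with $\theta<1$.

Moreover, $a_l$ is a convex combination of maps $T_g0$, where $g$ is a product of at most $l$ elements of $S$. Up to composition with $g^{-1}$ and $\pi(g)^{-1}$, the map $T_g0$ is given by $(X\iota(g,\cdot))\iota(g,\cdot)^{-1}$. Now $\iota(g,\cdot)$ is a product of at most $l$ orthogonal matrices. Each factor has $\hh_0$-derivatives bounded independently of $g$, because $\pi$ is orthogonal on $\hh_0$. Hence $\|\hat X^ka_l\|_0\le C_kl^{k+1}$. As $\hat X$ is skew-symmetric, $\|\hat X^kf\|_0^2\le\|f\|_0\|\hat X^{2k}f\|_0$. Applying this to $f=a_{l+1}-a_l$, we see that $\hat X^ka_l$ converges in $L^2$.

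For $X\in\sss_j$, write $\gamma=\gamma_j$ and $E=U_\gamma^{-1}a-a=-T_{\gamma^{-1}}0$, which is analytic. From $a=U_\gamma^{-l}a-\sum_{i<l}U_\gamma^{-i}E$ and~\eqref{eq:mautner} we obtain
\[
 a\circ\phi^X_t=a+r_t,\qquad r_t=-\sum_{i\ge0}\big((U_\gamma^{-i}E)\circ\phi^X_t-U_\gamma^{-i}E\big).
\]
By~\eqref{eq:equiv}, the $i$-th term is holomorphic in $t$ and $O(2^{-i})$ on a fixed disc. So $r_t$ is analytic in $t$ with values in the continuous maps. Finally,
\[
 a(\exp(tX)b,y)=(a+r_t)\big(b,\omega_X(t,b)^{-1}y\big),
\]
and for real $t$ the map $(a+r_t)(b,\cdot)$ lies in the finite dimensional space mentioned above. Hence the right-hand side is a smooth function of $t$ with values in $L^2$.
\end{proof}

We fix this $a$ and put
\[
 \tilde X=\hat X+a(X),\qquad \VV=\{\tilde X: X\in\hh_0\}\oplus\ff .
\]
Then $\gamma_*\tilde X=\widetilde{\pi(\gamma)X}$, and $\tilde X$ commutes with $O(n)$. So $\VV$ is a finite dimensional space of smooth divergence-free vector fields on which $\Gamma$ acts orthogonally. Together with the velocities of the flows $\phi^X$, it spans every tangent space of $N$.

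\subsection{Examples}

\subsubsection{Higher rank}\label{exa:higher}
Let $J$ be a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least two, and let $\Gamma$ be $J$ or a lattice in $J$. Then $\Gamma$ has property (T), and its finite dimensional representations are completely reducible~\cite[Chapter~IX]{margulis91}. So every analytic quasi-affine action of $\Gamma$ is of class $\QQ$. This includes the actions by automorphisms on tori and nilmanifolds, the actions by left translations on $H/\Lambda$, and their products with isometric actions.

\subsubsection{Isometric actions}
When $B$ is a point, the second condition in Definition~\ref{def:Q} is empty. Thus every isometric action of a Kazhdan group on an analytic Riemannian manifold is of class $\QQ$.

\section{From property (T) to global Sobolev estimates}\label{sec:estimates}

In this section $\WW=\WW_0\oplus\WW_1$ is a fixed representation, where $\WW_0$ is orthogonal and $\WW_1$ is either $0$ or $\hh_1$. We consider maps $f:N\to\EE\otimes\WW$, where $\EE$ is an arbitrary finite dimensional orthogonal representation. \emph{All constants are independent of $\EE$.} We extend $\Pi$ to such maps by letting it vanish on the $\WW_1$-component.

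Let $\nabla f$ be the map $X\mapsto Xf$ for $X\in\VV$. It takes values in $(\VV^*\otimes\EE)\otimes\WW$, so it is again a map of the kind considered, and
\begin{equation}\label{eq:commute}
 \nabla U_\gamma=U_\gamma\nabla,\qquad \nabla\Pi=\Pi\nabla .
\end{equation}
The first identity is clear. For the second, note that on the $\WW_0$-component the graph of the weak derivative $\nabla$ is a closed invariant subspace of an orthogonal representation. The projection onto the invariant vectors preserves any such subspace.

\begin{Lem}\label{lem:invariant}
If $f=\Pi f$ and $\nabla^kf\in L^2$ for $k\le l$, then
\[
 \|f\|_l\le C_l\sum_{k\le l}\|\nabla^kf\|_0 .
\]
In particular, $\Pi$ is bounded on every $H^l$ and preserves smoothness.
\end{Lem}
\begin{proof}
Let $X\in\sss_j$. By~\eqref{eq:mautner} we have $f\circ\phi^X_t=f$, that is,
\[
 f(\exp(tX)b,y)=f\big(b,\omega_X(t,b)^{-1}y\big).
\]
Differentiating $l$ times at $t=0$ expresses $\hat X^lf$ through $\ff$-derivatives of $f$ of order at most $l$, with bounded coefficients. Now apply~\eqref{eq:elliptic} to the words of length $l$ in $\VV$ and to the operators $\hat X^l$. The last assertion follows from~\eqref{eq:commute}.
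\end{proof}

For smooth $f$ and $X\in\sss_j$, put $D_X^kf=\partial_t^k(f\circ\phi^X_t)|_{t=0}$. This is a differential operator of order $k$, whose coefficients are continuous and uniformly bounded for $|X|\le1$. We fix an integer $s>\dim N/2$ so large that the inverse of each $\gamma_j$ has norm at most $2^{s-1}$ on $\WW$. By~\eqref{eq:equiv}, for $k\ge s$ and for either the $L^2$ norm or the supremum norm,
\[
 \sup_X\|D_X^kU_{\gamma_j}^{-1}f\|\le\tfrac12\sup_X\|D_X^kf\|,
\]
where $X$ ranges over the unit ball of $\sss_j$. Consequently
\begin{equation}\label{eq:hyperbolic}
 \sup_X\|D_X^kf\|\le2\sup_X\|D_X^k(U_{\gamma_j}^{-1}f-f)\|,\qquad k\ge s .
\end{equation}

\begin{Prop}\label{prop:apriori}
There is $C_1>0$ such that every smooth $f:N\to\EE\otimes\WW$ satisfies
\[
 \|f-\Pi f\|_s\le C_1\sup_{\gamma\in S}\|U_\gamma f-f\|_s .
\]
\end{Prop}
\begin{proof}
By Lemma~\ref{lem:invariant} we may replace $f$ by $f-\Pi f$ and assume $\Pi f=0$. We first claim that
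\begin{equation}\label{eq:L2}
 \|f\|_0\le C\sup_{\gamma\in S}\|U_\gamma f-f\|_0 .
\end{equation}
For the $\WW_0$-component this is~\eqref{eq:T}. By Lemma~\ref{lem:contract}, the space $\WW_1^*$ is spanned by finitely many subspaces $L$, each of which is preserved and contracted by a factor $1/2$ under the transpose of $\pi(\delta)$, for some $\delta\in S$. Regard $f(x)$ as a linear map $\WW^*\to\EE$, and let $f_L$ be its restriction to $L$. Then $\|(U_\delta f)_L\|_0\le\frac12\|f_L\|_0$, so $\|f_L\|_0\le2\|U_\delta f-f\|_0$. This proves~\eqref{eq:L2}.

By~\eqref{eq:commute}, inequality~\eqref{eq:L2} also applies to $\nabla^sf$. Therefore $\|f\|_0$ and $\|\nabla^sf\|_0$ are bounded by a multiple of $\sup_\gamma\|U_\gamma f-f\|_s$. By~\eqref{eq:hyperbolic}, so are the norms $\|D_X^sf\|_0$. The principal symbols of these operators have no common zero, and~\eqref{eq:elliptic} finishes the proof.
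\end{proof}

\section{Analytic vectors for the invariant vector fields}\label{sec:vectors}

We begin with a microlocal statement. It is close in spirit to the regularity lemma of~\cite{llave97}, and it is proved by the usual shift of contour in the FBI transform.

\begin{Lem}\label{lem:fbi}
Let $f$ be continuous on $N$ and analytic along each member of a family of admissible flows whose velocities span every tangent space. Then $f$ is analytic.
\end{Lem}
\begin{proof}
Regard $fm$ as a distribution on $\R^q$. Let $x_0\in N$, and let $\xi\in\R^q$ not be normal to $N$ at $x_0$. Choose a flow $\phi$ of the family whose velocity $V$ satisfies $\xi\cdot V(x_0)\ne0$. After reversing time if necessary, $\xi\cdot V(x)\ge c>0$ for $|x-x_0|\le r$. Put $\psi(z)=-i\xi\cdot(z-x_0)-(z-x_0)^2$. Since $\phi$ preserves $m$,
\[
 \int_Ne^{\lambda\psi}f\,dm=\int_Ne^{\lambda\psi(\phi_tx)}f(\phi_tx)\,dm(x)
\]
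for real $t$. By holomorphy the same holds for small complex $t$.

Take $t=-i\varepsilon$, so that $\phi_t(x)=x-i\varepsilon V(x)+O(\varepsilon^2)$. Then $\operatorname{Re}\psi(\phi_tx)\le-c\varepsilon+C\varepsilon^2$ if $|x-x_0|\le r$, and $\operatorname{Re}\psi(\phi_tx)\le C\varepsilon-r^2$ otherwise. For small $\varepsilon$ the integral thus decays exponentially as $\lambda\to+\infty$, uniformly near $(x_0,\xi)$. By the FBI characterization of the analytic wave front set~\cite{sjostrand82}, $\mathrm{WF}_a(fm)$ is contained in the conormal bundle of $N$. Pushing $fm$ forward under an analytic retraction onto $N$ gives $\mathrm{WF}_a(f)=\varnothing$.
\end{proof}

The next result is our nonlinear version of the argument in~\cite[Section~4]{afr21}. We keep $\WW$ and $s$ as in Section~\ref{sec:estimates}.

\begin{Prop}\label{prop:vectors}
There is $\varepsilon_0>0$ with the following property. Let $w:N\to\WW$ be smooth and satisfy
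\begin{equation}\label{eq:semilinear}
 \Pi w=0,\qquad U_\gamma w-w=E_\gamma(\cdot,w),\quad\gamma\in S,
\end{equation}
where $E_\gamma(x,v)$ is analytic in $(\gamma,x,v)$ near $S\times\operatorname{graph}w$. Suppose that
\begin{enumerate}
\item $\|D_vE_\gamma(\cdot,w)\|_s\le\varepsilon_0$ for all $\gamma\in S$, and
\item every $X\in\VV$ has the form $X(x)=\mathcal X(x,w(x))$, where $\mathcal X$ is an analytic vector field on $N\times\WW$ tangent to the first factor.
\end{enumerate}
Then $w$ is analytic.
\end{Prop}
\begin{proof}
Put $\alpha_k=\|\nabla^kw\|_s/k!$. For $\Theta(x,v)$ analytic near the graph of $w$ we have
\[
 X[\Theta(\cdot,w)]=(\mathcal X\Theta)(\cdot,w)+D_v\Theta(\cdot,w)Xw .
\]
Iterating, $\nabla^k[\Theta(\cdot,w)]$ is a sum of terms indexed by a subset of $\{1,\dots,k\}$, with $\mu$ elements say, and by a partition of its complement into $\nu$ blocks, of sizes $k_1,\dots,k_\nu\ge1$. The corresponding term is a word in $\mu$ fields $\mathcal X$ and $\nu$ derivatives $D_v$, applied to $\Theta$, evaluated at $(\cdot,w)$ and contracted with $\nabla^{k_1}w,\dots,\nabla^{k_\nu}w$. By the Cauchy estimates and~\eqref{eq:algebra}, its $H^s$ norm is at most
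\[
 A^{\mu+\nu+1}\mu!\,\nu!\prod_i\|\nabla^{k_i}w\|_s ,
\]
with $A\ge1$ independent of $k$. When we sum over ordered tuples $(k_1,\dots,k_\nu)$, these terms are counted by the factor $k!/(\mu!\,\nu!\,k_1!\cdots k_\nu!)$. Hence
\begin{equation}\label{eq:faa}
 \frac1{k!}\big\|\nabla^k[\Theta(\cdot,w)]-D_v\Theta(\cdot,w)\nabla^kw\big\|_s\le AQ_k,
\end{equation}
where
\[
 Q_k=\sum_{(\mu,\nu)\ne(0,1)}A^{\mu+\nu}\sum_{k_1+\dots+k_\nu=k-\mu}\alpha_{k_1}\cdots\alpha_{k_\nu}.
\]
For $\nu=0$ the inner sum is $1$ if $\mu=k$ and $0$ otherwise. Note that $Q_k$ involves only $\alpha_1,\dots,\alpha_{k-1}$. We choose one $A$ that works for all $E_\gamma$ with $\gamma\in S$, and for the coordinate functions of $N$.

By~\eqref{eq:commute}, $\Pi\nabla^kw=0$ and $U_\gamma\nabla^kw-\nabla^kw=\nabla^k[E_\gamma(\cdot,w)]$. We apply Proposition~\ref{prop:apriori} with $\EE=(\VV^*)^{\otimes k}$. Its constant does not depend on $k$, so
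\[
 \alpha_k\le C_1(C\varepsilon_0\alpha_k+AQ_k),
\]
where $C$ comes from~\eqref{eq:algebra}. If $C_1C\varepsilon_0\le1/2$, then after enlarging $A$ we get
\begin{equation}\label{eq:recursion}
 \alpha_k\le AQ_k,\qquad k\ge1 .
\end{equation}
By the implicit function theorem, the equation
\[
 y=A\Big(\frac1{(1-At)(1-Ay)}-1-Ay\Big)
\]
has a holomorphic solution $y(t)=\sum_{k\ge1}y_kt^k$ near $0$. Its coefficients satisfy~\eqref{eq:recursion} with equality. By induction, $\alpha_k\le AQ_k\le y_k$. Since $H^s$ embeds in $C^0$, it follows that $w$ is analytic along the flow of every $X\in\VV$. Applying~\eqref{eq:faa} to the coordinate functions shows that these flows are admissible.

Now fix $j$, and let $\alpha_k$ instead denote the supremum of $|D_X^kw(x)|/k!$ over $x\in N$ and over the unit ball of $\sss_j$. By Lemma~\ref{lem:stable}, the functions $(t,v)\mapsto E_{\gamma_j^{-1}}(\phi^X_tx,v)$ are uniformly analytic near $(0,w(x))$. The ordinary chain rule therefore gives the analogue of~\eqref{eq:faa} for $D_X^k$ in the supremum norm. If $\varepsilon_0$ is small, \eqref{eq:hyperbolic} then yields~\eqref{eq:recursion} for $k\ge s$. Enlarging $A$ gives it for $k<s$ as well, because $Q_k\ge1$. So $w$ is analytic along the flows $\phi^X$, and Lemma~\ref{lem:fbi} applies.
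\end{proof}

\begin{Cor}\label{cor:analyticV}
The vector fields in $\VV$ are analytic.
\end{Cor}
\begin{proof}
Take $\WW=\hh_0^*\otimes\ff$ and $w=a$. Then~\eqref{eq:semilinear} holds with $E_\gamma=-T_\gamma0$, which does not depend on $v$. The second hypothesis holds with $\mathcal X(x,v)=\hat X+v(X)$ for the fields $\tilde X$, and trivially for those in $\ff$.
\end{proof}

\section{The main result and an application to local rigidity}\label{sec:main}

We now take $\WW_0=\hh_0\oplus\R^n$ and $\WW_1=\hh_1$. The group $\Gamma$ acts trivially on $\R^n$, and we write $\pi$ for its action on $\WW$. The group $O(n)$ acts on the summand $\R^n$.

Let $0<\eta\le1$. For $v=v_0+v_Y+v_1\in\hh_0\oplus\R^n\oplus\hh_1$, consider the vector field $\tilde v_0+v_Y+\eta\hat v_1$ on $N$. Let $e(x,v)\in M$ be the projection of the image of $x$ under its time-one map. By Corollary~\ref{cor:analyticV}, $e$ is analytic, and $e(x,\cdot)$ is a chart around $p(x)$. The map $e$ is $O(n)$-invariant. Hence every $O(n)$-equivariant $w:N\to\WW$ defines a map $\Psi_w:M\to M$ by
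\[
 \Psi_w(p(x))=e(x,w(x)).
\]
The invariance of $\VV$ gives
\begin{equation}\label{eq:eequiv}
 \rho_0(\gamma)e(x,v)=e(\gamma x,\pi(\gamma)v),\qquad v\in\WW_0 .
\end{equation}
Thus $\Psi_\zeta$ commutes with $\rho_0$ whenever $\zeta=\Pi\zeta$. Note also that $\Pi$ preserves $O(n)$-equivariance.

Fix a small closed ball $\Omega\subset\WW$ about $0$. For an analytic action $\rho$ on $M$ that is close to $\rho_0$ on $S$, define $E_\gamma$ on $N\times\Omega$, for $\gamma\in S$, by
\begin{equation}\label{eq:defE}
 e\big(\gamma^{-1}x,\ \pi(\gamma)^{-1}(v+E_\gamma(x,v))\big)=\rho(\gamma)^{-1}e(x,v).
\end{equation}
This function is analytic. If $w$ is small and $\rho(\gamma)\Psi_w=\Psi_w\rho_0(\gamma)$ for all $\gamma$, then $U_\gamma w-w=E_\gamma(\cdot,w)$.

Let $E^\eta_\gamma$ be the function obtained for $\rho=\rho_0$. It takes values in $\R^n$ because the action on $B$ is affine, and by~\eqref{eq:eequiv} it vanishes when $v_1=0$. Moreover $E^\eta_\gamma(x,v)=E^1_\gamma(x,v_0+v_Y+\eta v_1)$. So $\Omega$ can be chosen independently of $\eta$, and
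\begin{equation}\label{eq:eta}
 \sup_{\gamma\in S}\|E^\eta_\gamma\|_{C^{s+1}(N\times\Omega)}=O(\eta).
\end{equation}

The next lemma selects the conjugacy that will turn out to be analytic.

\begin{Lem}\label{lem:gauge}
Fix $\eta$. If a smooth diffeomorphism $\Psi$ of $M$ is close enough to the identity in $C^{s+1}$, there are smooth equivariant maps $\zeta,w:N\to\WW$ such that
\[
 \Pi\zeta=\zeta,\qquad \Pi w=0,\qquad \Psi\circ\Psi_\zeta=\Psi_w .
\]
Both tend to $0$ in $H^s$ as $\Psi$ tends to the identity in $C^{s+1}$.
\end{Lem}
\begin{proof}
Define $G$ on $N\times\Omega$ by $e(x,v+G(x,v))=\Psi(e(x,v))$. It is smooth, equivariant and $C^{s+1}$-small. We have $\Psi\circ\Psi_\zeta=\Psi_w$ with $w=\zeta+G(\cdot,\zeta)$. It therefore suffices to find a small smooth solution of $\zeta=-\Pi G(\cdot,\zeta)$.

By Lemma~\ref{lem:invariant}, the right-hand side is a contraction of a small ball of $H^s$. So the smooth iterates $\zeta_0=0$, $\zeta_{l+1}=-\Pi G(\cdot,\zeta_l)$ converge to a solution $\zeta$ with $\|\zeta\|_s\le C\|G\|_{C^s}$.

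Suppose that $\|\nabla^i\zeta_l\|_s$ is bounded in $l$ for all $i<k$. In $\nabla^k[G(\cdot,\zeta_l)]$, the only term that involves $\nabla^k\zeta_l$ is $D_vG(\cdot,\zeta_l)\nabla^k\zeta_l$. Since $\Pi$ commutes with $\nabla$, and its norm on $H^s$ does not depend on $\EE$, we obtain
\[
 \|\nabla^k\zeta_{l+1}\|_s\le\tfrac12\|\nabla^k\zeta_l\|_s+C_k ,
\]
under a smallness condition on $G$ that does not depend on $k$. By induction, all $\nabla^k\zeta$ lie in $L^2$. Hence $\zeta$ is smooth by Lemma~\ref{lem:invariant}.
\end{proof}

\begin{Thm}\label{thm:main}
Let $\Gamma$ have property (T), and let $\rho_0$ be an action of class $\QQ$ on $M$. Let $\rho$ be an analytic action of $\Gamma$ on $M'$, and let $\Phi:M\to M'$ be a smooth diffeomorphism with $\rho(\gamma)\circ\Phi=\Phi\circ\rho_0(\gamma)$ for all $\gamma\in\Gamma$. Then for every $r\ge1$ there is a smooth diffeomorphism $z$ of $M$, commuting with $\rho_0$ and arbitrarily $C^r$-close to the identity, such that $\Phi\circ z$ is analytic. In particular, $\rho$ and $\rho_0$ are analytically conjugate.
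\end{Thm}
\begin{proof}
Take $s$ as in Section~\ref{sec:estimates}, with $s>r+\dim N/2$. There is $\varepsilon_1>0$ such that the first hypothesis of Proposition~\ref{prop:vectors} holds whenever $\|E_\gamma\|_{C^{s+1}}\le\varepsilon_1$, $\|w\|_s\le1$ and $w$ takes values in the interior of $\Omega$. By~\eqref{eq:eta}, we can fix $\eta$ so that $\|E^\eta_\gamma\|_{C^{s+1}}\le\varepsilon_1/2$ for all $\gamma\in S$.

Approximate $\Phi$ in $C^\infty$ by an analytic diffeomorphism $h:M\to M'$. Put $\Psi=h^{-1}\Phi$ and $\rho'(\gamma)=h^{-1}\rho(\gamma)h$. The action $\rho'$ is analytic and equals $\Psi\rho_0\Psi^{-1}$. As $h\to\Phi$, the map $\Psi$ tends to the identity and $\rho'(\gamma)$ tends to $\rho_0(\gamma)$ in $C^\infty$, uniformly on $S$. So for $h$ close to $\Phi$, the functions $E_\gamma$ attached to $\rho'$ by~\eqref{eq:defE} have $C^{s+1}$ norm at most $\varepsilon_1$, and Lemma~\ref{lem:gauge} provides $\zeta$ and $w$, as small in $H^s$ as we like.

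The map $z=\Psi_\zeta$ is $C^r$-close to the identity, so it is a diffeomorphism, and it commutes with $\rho_0$. Hence $\Psi_w=\Psi\circ z$ conjugates $\rho_0$ to $\rho'$, and $w$ satisfies~\eqref{eq:semilinear}. The second hypothesis of Proposition~\ref{prop:vectors} holds by Corollary~\ref{cor:analyticV}. Thus $w$ is analytic, and so is $\Phi\circ z=h\circ\Psi_w$.
\end{proof}

\subsection{Analytic local rigidity}

Let $\Gamma$ be as in Section~\ref{exa:higher}, and let $H$ be a connected real algebraic group. The theorem of Fisher and Margulis~\cite[Theorem~1.1]{fm09} states that every smooth action of $\Gamma$ that is sufficiently $C^\infty$-close to a smooth quasi-affine action on $H/\Lambda\times Y$ is smoothly conjugate to it. Closeness is measured on a compact generating set. Combining this with Theorem~\ref{thm:main} gives:

\begin{Cor}\label{cor:local}
Let $J$ be a connected semisimple Lie group with finite center, all of whose simple factors have real rank at least two, and let $\Gamma$ be $J$ or a lattice in $J$. Let $\rho_0$ be an analytic quasi-affine action of $\Gamma$ on $H/\Lambda\times Y$, with $H$ a connected real algebraic group. Then every analytic action of $\Gamma$ that is sufficiently $C^\infty$-close to $\rho_0$ is analytically conjugate to $\rho_0$.
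\end{Cor}

For isometric actions the result holds for every Kazhdan group, and no perturbation is involved.

\begin{Cor}\label{cor:metric}
If an analytic action of a group with property (T) on a compact manifold preserves a smooth Riemannian metric, then it preserves an analytic Riemannian metric.
\end{Cor}
\begin{proof}
The closure $L$ of the image of $\Gamma$ in the isometry group is a compact Lie group acting smoothly. Such an action is smoothly conjugate to an analytic action of $L$ on an analytic manifold $Y$~\cite{illman95}. Averaging gives an $L$-invariant analytic metric on $Y$, so the induced action of $\Gamma$ on $Y$ is of class $\QQ$. Transport this metric by the analytic conjugacy given by Theorem~\ref{thm:main}.
\end{proof}

\subsection{Remarks on the hypotheses}\label{sec:remarks}

The correction $z$ cannot be omitted from Theorem~\ref{thm:main}, since every smooth diffeomorphism conjugates the trivial action to itself.

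The theorem also fails without property (T). Choose an irrational $\alpha$ and rapidly increasing integers $q_l$ with $\operatorname{dist}(q_l\alpha,\Z)\le e^{-q_l}$, and put
\[
 u(x)=\sum_le^{-\sqrt{q_l}}\cos(2\pi q_lx).
\]
Then $u$ is smooth and not analytic, whereas $u(x+\alpha)-u(x)$ is analytic. Take $\beta$ such that $1,\alpha,\beta$ are rationally independent. The map $\Phi(x,y)=(x,y+u(x))$ conjugates the translation by $(\alpha,\beta)$ on $\R^2/\Z^2$ to an analytic diffeomorphism. Only translations commute with this minimal translation, so no smooth conjugacy between the two maps is analytic.

\end{document}
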